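\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\Gr}{\mathcal Gr}
\newcommand{\MC}{\mathcal C}
\newcommand{\MK}{\mathcal K}
\newcommand{\ab}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\cb}{\mathbf c}
\newcommand{\db}{\mathbf d}
\newcommand{\eb}{\mathbf e}
\newcommand{\gb}{\mathbf g}
\newcommand{\hb}{\mathbf h}
\newcommand{\mb}{\mathbf m}
\newcommand{\rb}{\mathbf r}
\newcommand{\ub}{\mathbf u}
\newcommand{\vb}{\mathbf v}
\newcommand{\xb}{\mathbf x}
\newcommand{\yb}{\mathbf y}
\newcommand{\zb}{\mathbf z}
\newcommand{\ob}{\mathbf 0}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\ch}{ch}

\newtheorem{Theorem}{Theorem}[section]
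\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Question}[Theorem]{Question}

\begin{document}

\title{An almost linear degree bound for Graver bases of toric ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $I_A$ be a toric ideal of degree $V$. We prove that every element of the Graver basis of $I_A$, and hence of every reduced Gr\"obner basis, has degree at most $V$ times a fixed power of $\log V$, whatever the dimension and the codimension. This is optimal up to the logarithmic factor. The general bound known before, due to Sturmfels, is $V$ times the codimension, which can be quadratic in $V$. More precisely, we show that every Graver basis element is a conformal combination of circuits with coefficient sum $O(\log^9V)$, and that a sum of order $\log V$ can be necessary. The proof rests on a structure theorem valid for all toric ideals: after contracting $O(\log^2V)$ columns of $A$ and deleting zero and repeated columns, the codimension drops to $O(\log^2V)$.
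\end{abstract}

\maketitle

\section*{Introduction}

A basic problem about toric ideals is to bound the degrees of the binomials in their bases. These degrees govern the cost of Gr\"obner basis computations, the size of Markov moves in statistics, and the size of test vectors in integer programming. Circuits can be written down by linear algebra, and their degrees never exceed the degree of the toric variety. The difficulty is to control how far the remaining bases can move away from the circuits. This paper determines that distance up to the exponent of a logarithm. We first recall the background and then state the results as Theorems A--D.

Throughout, $A=[\ab_1,\dots,\ab_n]\in\ZZ^{d\times n}$ is an arbitrary integer matrix and $I_A$ is its toric ideal. We identify $\ub\in\Ker_\ZZ(A)$ with the binomial $x^{\ub^+}-x^{\ub^-}$, whose degree is $\deg\ub=\max\{\|\ub^+\|_1,\|\ub^-\|_1\}$. The \emph{degree} $V$ of $I_A$ is the degree of the variety that it defines. It equals the normalized volume of $\conv(\ob,\ab_1,\dots,\ab_n)$ with respect to the lattice $\ZZ A$, see \cite[Chapter 4]{St1}.

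\subsection*{Degrees of the various bases}
The Graver basis $\Gr(A)$ contains the set of circuits $\MC(A)$ and all reduced Gr\"obner bases. If $I_A$ is positively graded, it also contains all minimal Markov bases. Write $\deg\Gr(A)$ and $\deg\MC(A)$ for the largest degrees in these two sets. Sturmfels \cite[Section 4]{St2} proved that
\[
\deg\MC(A)\le V\qquad\text{and}\qquad \deg\Gr(A)\le\codim(I_A)\cdot\deg\MC(A).
\]
Thus $\deg\Gr(A)\le\codim(I_A)\cdot V$. The codimension can be $V-1$, so this bound can be quadratic in $V$. To our knowledge it has remained the best general bound in terms of the degree. For instance, it is an ingredient of the recent regularity estimate in \cite{CH}.

A linear bound has been expected since the 1990s. The Eisenbud--Goto conjecture fails for arbitrary prime ideals \cite{MP}, but it is open for toric ones, and it predicts that a homogeneous $I_A$ is generated in degree at most $V$, see \cite[Conjecture 4.1]{St2}. This is known in codimension two \cite{PS}. For projective monomial curves it is known even for the Graver basis \cite{DGS}.

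Sturmfels proposed to approach the general case through circuits, and asked whether $\deg\Gr(A)=\deg\MC(A)$. Ho\c sten and Thomas found a counterexample, which led to the true circuit conjecture \cite[Conjecture 4.8]{St2}. Tatakis and Thoma disproved that conjecture as well, and showed that $\deg\Gr(A)$ is not bounded by any polynomial in the circuit degrees \cite{TT1,TT2}. An account of this history is given in \cite{Ho}.

\subsection*{The distance from circuits to the Graver basis}
Our main result says that the approach through circuits does work, at the price of a power of $\log V$. A vector $\gb$ is \emph{conformal} to $\ub$ if $g_iu_i>0$ whenever $g_i\ne0$. Every $\ub\in\Ker_\ZZ(A)$ can be written as $\ub=\sum_j\lambda_j\gb_j$, where the $\lambda_j$ are nonnegative real numbers and the $\gb_j$ are circuits conformal to $\ub$. We call the least possible value of $\sum_j\lambda_j$ the \emph{circuit height} $\ch(\ub)$. For Graver basis elements, the classical bounds on this height are linear in the codimension \cite{LTZ,St1}. Put
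\[
\ell=\lceil\log_2(2V)\rceil\qquad\text{and}\qquad\kappa(V)=10^{10}\,\ell^8(\log_22\ell)^4 ,
\]
so that $\kappa(V)=O(\log^9V)$. We have not tried to optimize the constants.

\smallskip
\noindent\textbf{Theorem A} (Theorem~\ref{main} and Example~\ref{lower}) \textit{If $I_A$ has degree $V$, then $\ch(\ub)\le\kappa(V)$ for every $\ub\in\Gr(A)$. There are homogeneous toric ideals of arbitrarily large degree $V$ with a Graver basis element of circuit height $\frac12\log_2(2V)$.}
\smallskip

In particular, the codimension in Sturmfels' inequality can be replaced by $\kappa(V)$.

\smallskip
\noindent\textbf{Theorem B} (Corollary~\ref{degree}) \textit{Every toric ideal $I_A$ of degree $V$ satisfies
\[
\deg\Gr(A)\ \le\ \kappa(V)\cdot\deg\MC(A)\ \le\ \kappa(V)\cdot V .
\]
Hence all reduced Gr\"obner bases of $I_A$ have degree $O(V\log^9V)$.}
\smallskip

The rational normal curve of degree $V$ has the circuit $x_1^V-x_0^{V-1}x_V$, so Theorem B is optimal up to the logarithmic factor. It also combines well with the bouquet decomposition of Petrovi\'c, Thoma and Vladoiu \cite{PTV}: the factor $\kappa$ may be evaluated at the degree of the bouquet ideal, see Corollary~\ref{bouquet}.

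We do not prove the exact inequality $\deg\Gr(A)\le V$ in general. Theorem B gives it whenever all circuits have degree at most $V/\kappa(V)$.

\subsection*{Two ingredients}
The dimension and the codimension of $I_A$ can both be as large as $V-1$ at the same time. The first ingredient shows that this can happen in essentially one way.

\smallskip
\noindent\textbf{Theorem C} (Theorem~\ref{structure}) \textit{Let $I_A$ have degree $V$. There are at most $8\ell^2$ columns of $A$ such that, modulo their span, the distinct nonzero columns of $A$ satisfy at most $36\ell^2$ independent linear relations.}
\smallskip

Theorem C partitions the columns into classes, according to their images. The second ingredient bounds the circuit height from such a partition alone, with no reference to volume. Roughly, we call $A$ \emph{$p$-tame} if the class sums of its kernel vectors span a space of dimension at most $p$, and any $p+1$ differences of columns within classes satisfy a nontrivial relation with coefficients $0,\pm1$. See Definition~\ref{tame} for the precise notion.

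\smallskip
\noindent\textbf{Theorem D} (Theorem~\ref{tameheight}) \textit{If $A$ is $p$-tame, then $\ch(\ub)\le100p^4$ for every $\ub\in\Gr(A)$.}
\smallskip

\subsection*{Related ideas}
Theorem A resembles the classical bound $m(1+\ln(|G|/m))$ on the length of a minimal zero-sum sequence in a finite abelian group $G$ of exponent $m$, see \cite{AGP}. Theorem C is in the spirit of the Cayley decompositions of \cite{HNP}, where the parameter is the degree of the $h^*$-polynomial.

The proof of Theorem D uses a lemma of Paat, Weismantel and Weltge \cite{PWW}. Kuhlmann, Oertel and Wengiel \cite{KOW} applied that lemma to Graver bases by factoring $A$ through a totally unimodular matrix with few rows, in which case rounding is exact; compare also \cite{BHWZ}. In our setting rounding leaves an error, and we cancel it with a reserve of short relations. Reserving a few summands for later corrections is a familiar device in the study of subset sums \cite{SV}, and it has also been used in integer programming \cite{CMZ}.

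\section{Contractions of a toric ideal}\label{sec:structure}

In this section we prove Theorem C. We write $\codim(A)=\dim\Ker_\RR(A)$. For $F\subset[n]$, let $r_A(F)$ be the rank of the set of Gale transforms $\{G(\ab_i):i\in F\}$. Equivalently, $r_A(F)$ is the dimension of the projection of $\Ker_\RR(A)$ to $\RR^F$.

Let $P_A=\conv(\ob,\ab_1,\dots,\ab_n)$, and let $\vol(A)$ be its normalized volume with respect to the lattice $\ZZ^d\cap\RR A$. This is a positive integer, equal to $1$ when $P_A$ is a point. If $\ZZ A=\ZZ^d$, then $\vol(A)$ is the degree of $I_A$.

\begin{Definition}\label{minors}
Let $Z\subset[n]$, and let $H$ be the real span of $\{\ab_i:i\in Z\}$. The \emph{restriction} $A|Z$ consists of the columns indexed by $Z$. The \emph{contraction} $A/Z$ consists of the images of the other columns in the lattice $\ZZ^d/(\ZZ^d\cap H)$. A matrix is \emph{reduced} if its columns are distinct and nonzero. We obtain $A^\red$ from $A$ by keeping one copy of each nonzero column.
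\end{Definition}

The space $\Ker_\RR(A|Z)$ consists of the vectors of $\Ker_\RR(A)$ supported on $Z$. The space $\Ker_\RR(A/Z)$ is the projection of $\Ker_\RR(A)$ to the coordinates outside $Z$. Clearly $\vol(A^\red)=\vol(A)$.

We record the identifications made in $(A/Z)^\red$ by a $0/1$ matrix $S_Z$ with $n$ columns. Its rows are indexed by the columns of $(A/Z)^\red$. Its $i$-th column is zero if $\ab_i\in H$, and otherwise has a single $1$, in the row given by the image of $\ab_i$. From the description of the kernel of a contraction we get
\begin{equation}\label{onto}
S_Z\bigl(\Ker_\RR(A)\bigr)=\Ker_\RR\bigl((A/Z)^\red\bigr).
\end{equation}

We need four standard properties of the volume.

\begin{Lemma}\label{volume}
Let $A$ have rank $r$.
\begin{enumerate}
\item[(a)] $\vol(A)\ge\vol(A|Z)\cdot\vol(A/Z)$ for every $Z\subset[n]$. In particular, restriction and contraction do not increase the volume.
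\item[(b)] If $A$ is reduced and its columns are linearly dependent, then $\vol(A)\ge2$.
\item[(c)] For $h\in\NN$, the polytope $hP_A$ has at most $\vol(A)\binom{r+h}{h}$ lattice points.
\item[(d)] Linearly independent differences of points of $\{\ob,\ab_1,\dots,\ab_n\}$ generate a lattice of index at most $\vol(A)$ in its saturation in $\ZZ^d$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Let $H$ be as in Definition~\ref{minors}, and let $k=\dim H$. The section $P_A\cap H$ contains $P_{A|Z}$, and the projection of $P_A$ along $H$ is $P_{A/Z}$. By the Rogers--Shephard inequality \cite{RS}, the product of the Euclidean volumes of this section and this projection is at most $\binom rk$ times the Euclidean volume of $P_A$. After normalization this gives (a).

(b) A lattice polytope of dimension $r$ and normalized volume $1$ is a unimodular simplex, so it has $r+1$ lattice points. But $P_A$ has at least $r+2$.

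(c) By \cite{Sta}, the number of lattice points of $hP_A$ is $\sum_ih_i^*\binom{r+h-i}{r}$, where the $h_i^*$ are nonnegative and have sum $\vol(A)$.

(d) Add columns of $A$ to the given differences to get a basis $\db_1,\dots,\db_r$ of $\RR A$. The index in question is at most $|\det(\db_1,\dots,\db_r)|$, computed in the lattice $\ZZ^d\cap\RR A$. This number is the normalized mixed volume of $r$ segments contained in $P_A$. By monotonicity of mixed volumes, it is at most $\vol(A)$.
\end{proof}

For the rest of this section we fix an integer $V\ge1$ and put $\ell=\lceil\log_2(2V)\rceil$. A \emph{short dependence} of a matrix is a linearly dependent set of at most $8\ell$ of its columns.

\begin{Lemma}\label{short}
Let $A$ have $n$ columns, volume at most $V$ and codimension $c$. If $c\ge4\ell$ and $n\le4c$, then $A$ has a short dependence.
\end{Lemma}

\begin{proof}
Put $h=4\ell$ and $r=n-c$, so that $r+h\le4c$. There are $\binom{n+h}{h}$ vectors $\vb\in\NN^n$ with $\|\vb\|_1\le h$, and $A\vb\in hP_A$ for each of them. Moreover
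\[
\binom{n+h}{h}\Big/\binom{r+h}{h}=\prod_{i=1}^h\Bigl(1+\frac{c}{r+i}\Bigr)\ge\Bigl(\frac54\Bigr)^{4\ell}>2^\ell>V .
\]
By Lemma~\ref{volume}(c), two of these vectors have the same image. Their difference is a nonzero element of $\Ker_\ZZ(A)$ with at most $2h$ nonzero coordinates.
\end{proof}

\begin{Lemma}\label{greedy}
If $\vol(A)\le V$, then there is a set $Z\subset[n]$ with $|Z|\le8\ell^2$ such that $(A/Z)^\red$ has no short dependence.
\end{Lemma}

\begin{proof}
Start with $Z=\emptyset$. If $(A/Z)^\red$ has a short dependence, choose one index for each of its columns, and let $T$ be the set of these indices. Lemma~\ref{volume}(a) and (b) give
\[
\vol(A/Z)\ge\vol\bigl((A/Z)|T\bigr)\cdot\vol\bigl(A/(Z\cup T)\bigr)\ge2\vol\bigl(A/(Z\cup T)\bigr).
\]
Replace $Z$ by $Z\cup T$ and repeat. Volumes are positive integers, so there are at most $\log_2V\le\ell$ steps. Each step adds at most $8\ell$ indices.
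\end{proof}

Lemma~\ref{short} says nothing when the number of columns is large compared with the codimension. This occurs, for example, when $A$ has large bouquets, that is, many parallel Gale transforms. The next lemma shows that such a crowded part of the Gale transform has small rank.

\begin{Lemma}\label{three}
Let $\vol(A)\le V$. Suppose that $F_1,F_2,F_3\subset[n]$ are pairwise disjoint, and that the Gale transforms indexed by each of them form a basis of the same $k$-dimensional space. Then $k<32\ell^2$.
\end{Lemma}

\begin{proof}
After contracting all other columns, we may assume that $[n]=F_1\cup F_2\cup F_3$. Then $n=3k$ and $\codim(A)=k$, and $\Ker_\RR(A)$ projects injectively to each $\RR^{F_j}$. Consequently, for every subspace $W\subset\Ker_\RR(A)$, the union $\supp(W)$ of the supports of its vectors satisfies
\begin{equation}\label{support}
|\supp(W)|\ge3\dim W .
\end{equation}

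Choose $Z$ by Lemma~\ref{greedy}. Put $D=(A/Z)^\red$ and $W=\Ker_\RR(A)\cap\Ker_\RR(S_Z)$. By \eqref{onto} we have $\codim(D)=k-\dim W$.

Let $t$ be the number of columns of $A/Z$ that are deleted in passing to $D$. The vectors of $\Ker_\RR(S_Z)$ supported outside $Z$ form a space of dimension $t$. Each of them lies in $\Ker_\RR(A/Z)$, and so it is the projection of a vector of $W$. Hence $t\le\dim W$.

An index of $\supp(W)\setminus Z$ belongs to a column of $A/Z$ that is zero or occurs at least twice. There are at most $2t$ such indices. Now \eqref{support} yields
\[
3\dim W\le|Z|+2t\le|Z|+2\dim W ,
\]
and therefore $\codim(D)\ge k-|Z|\ge k-8\ell^2$.

Suppose that $k\ge32\ell^2$. Then $\codim(D)\ge3k/4\ge4\ell$, and $D$ has at most $3k\le4\codim(D)$ columns. By Lemma~\ref{short}, the matrix $D$ has a short dependence. This contradicts the choice of $Z$.
\end{proof}

We can now prove the structure theorem. We use Edmonds' base packing theorem \cite{Ed}: a matroid on a set $F$, with rank function $r$, has three pairwise disjoint bases if and only if $|F\setminus F'|\ge3(r(F)-r(F'))$ for all $F'\subset F$.

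\begin{Theorem}\label{structure}
If $\vol(A)\le V$, then there is a set $Z\subset[n]$ with
\[
|Z|\le8\ell^2\qquad\text{and}\qquad\codim\bigl((A/Z)^\red\bigr)\le36\ell^2 .
\]
\end{Theorem}

\begin{proof}
Choose $Z$ by Lemma~\ref{greedy}, and put $D=(A/Z)^\red$. Then $\vol(D)\le V$, and $D$ has no short dependence. Let $E$ index the columns of $D$, write $r=r_D$, and choose $F\subset E$ so that $|F|-3r(F)$ is as large as possible.

Comparing $F$ with its subsets gives Edmonds' condition for the Gale transforms indexed by $F$. Hence $F$ contains three disjoint bases, and $r(F)<32\ell^2$ by Lemma~\ref{three}.

The kernel of $D|(E\setminus F)$ consists of the vectors of $\Ker_\RR(D)$ that vanish on $F$. So this restriction has codimension $c=r(E)-r(F)$. Comparing $F$ with $E$ gives $|E\setminus F|\le3c$. Since there is no short dependence, Lemma~\ref{short} forces $c<4\ell$. Thus $\codim(D)=r(F)+c\le36\ell^2$.
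\end{proof}

\begin{Example}
The Segre variety $\mathbb P^1\times\mathbb P^{k-1}$ is given by the columns $\eb_i\oplus\eb_j\in\ZZ^2\oplus\ZZ^k$. It has degree $k$, dimension $k$ and codimension $k-1$. Contract the two columns with $j=1$. For each $j\ge2$, the two remaining columns with that index become equal, and the resulting $k-1$ vectors are independent. The reduced contraction therefore has codimension $0$.

On the other hand, let $A$ be block diagonal with $k$ blocks $(1\ \ 2)$, so that $V=2^k$. Each block that avoids $Z$ contributes $1$ to the codimension of $(A/Z)^\red$. Hence the two quantities in Theorem~\ref{structure} can have sum at least $\log_2V$ for every $Z$.
\end{Example}

\section{On tame matrices}\label{sec:tame}

This section proves Theorem D, and is independent of Section~\ref{sec:structure}. Inequalities, minima and absolute values of vectors are taken coordinatewise.

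A \emph{partition matrix} is a matrix $S$ with entries $0,\pm1$ and at most one nonzero entry in each column. Its circuits are of two kinds: the vectors $\pm\eb_i$, where the $i$-th column is zero, and the vectors $\pm\eb_i\pm\eb_j\in\Ker_\ZZ(S)$, where the columns $i\ne j$ have their nonzero entries in the same row. A finite sequence of vectors is \emph{dissociated} if its subsums are pairwise distinct. Equivalently, it satisfies no nontrivial linear relation with coefficients $0,\pm1$.

\begin{Definition}\label{tame}
Let $p\ge1$ be an integer. The matrix $A$ is \emph{$p$-tame} if there is a partition matrix $S$ with $n$ columns such that:
\begin{enumerate}
\item[(i)] $\dim S(\Ker_\RR(A))\le p$;
\item[(ii)] no sequence $A\mb_0,\dots,A\mb_p$ with $\mb_0,\dots,\mb_p\in\MC(S)$ is dissociated.
\end{enumerate}
\end{Definition}

We begin with two rounding lemmas. The first restates \cite[Lemma 1]{PWW}, which says the following. If $\yb_1,\dots,\yb_k\in\ZZ^e$ with $e\ge1$, and $\alpha_1,\dots,\alpha_k\ge0$ have sum at least $e$, then there are $\beta_j\in[0,\alpha_j]$, not all zero, with $\sum_j\beta_j\yb_j\in\ZZ^e$.

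\begin{Lemma}\label{pww}
Let $\yb_1,\dots,\yb_k$ lie in a lattice $\Gamma$ of rank at most $e$, and let $\alpha_1,\dots,\alpha_k\ge0$. Then there are $\beta_j\in[0,\alpha_j]$ with $\sum_j\beta_j\yb_j\in\Gamma$ and $\sum_j(\alpha_j-\beta_j)\le e$.
\end{Lemma}

\begin{proof}
We may assume that $\Gamma\neq0$. The vectors $\beta\in\prod_j[0,\alpha_j]$ with $\sum_j\beta_j\yb_j\in\Gamma$ form a nonempty compact set. Choose one with the largest coordinate sum. If $\sum_j(\alpha_j-\beta_j)>e$, then the quoted lemma, applied to the weights $\alpha_j-\beta_j$, produces a vector with a larger sum.
\end{proof}

\begin{Lemma}\label{round}
Let $S$ be a partition matrix, let $\Phi\colon\RR^n\to\RR^e$ be linear, and let $\yb\in\RR^n$ be such that $S\yb$ is integral. Then there are $\yb'\in\RR^n$ and $\zb\in\ZZ^n$, both between $\lfloor\yb\rfloor$ and $\lceil\yb\rceil$, such that
\[
S\zb=S\yb'=S\yb,\qquad\Phi(\yb')=\Phi(\yb),\qquad\|\zb-\yb'\|_1\le2e .
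\]
\end{Lemma}

\begin{proof}
Let $\yb'$ be a vertex of the polytope
\[
\{\xb:\ \lfloor\yb\rfloor\le\xb\le\lceil\yb\rceil,\ S\xb=S\yb,\ \Phi(\xb)=\Phi(\yb)\},
\]
and let $T$ be the set of its nonintegral coordinates. Since $\yb'$ is a vertex, the map $(S,\Phi)$ is injective on $\RR^T$. Since $S\yb'$ is integral, the support of a row of $S$ cannot meet $T$ in exactly one index. These supports are disjoint, so at most $|T|/2$ of them meet $T$. Hence $|T|\le|T|/2+e$, that is, $|T|\le2e$.

The same argument, applied to $\yb'$ with $e=0$, gives an integer vector $\zb$ between $\lfloor\yb'\rfloor$ and $\lceil\yb'\rceil$ with $S\zb=S\yb'$. It satisfies $\|\zb-\yb'\|_1\le|T|$.
\end{proof}

From now on we fix a $p$-tame matrix $A$, a matrix $S$ as in Definition~\ref{tame}, and an element $\ub\in\Gr(A)$. Tameness is preserved if we delete the same columns of $A$ and $S$, or change their signs. So in bounding $\ch(\ub)$ we may and do assume that all coordinates of $\ub$ are positive. Then
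\begin{equation}\label{primitive}
\text{the only }\vb\in\Ker_\ZZ(A)\text{ with }\ob\le\vb\le\ub\text{ are }\ob\text{ and }\ub .
\end{equation}

The cone $\MK=\{\xb\in\Ker_\RR(A):\xb\ge\ob\}$ is generated by the nonnegative circuits of $A$. By linear programming duality, there is a linear form $w$ on $\RR^n$ with
\[
w(\ub)=\ch(\ub)\qquad\text{and}\qquad w(\gb)\le1\ \text{ for all circuits }\gb\in\MK .
\]
For $\cb\in\NN^n$ we define
\[
f(\cb)=\max\{w(\xb):\ \xb\in\MK,\ \xb\le\cb\}.
\]

\begin{Lemma}\label{lipschitz}
For $\xb\in\MK$ and $\cb\in\NN^n$ we have $f(\cb)\ge w(\xb)-\|(\xb-\cb)^+\|_1$. In particular, $f(\cb')\ge f(\cb)-\|\cb-\cb'\|_1$ for all $\cb'\in\NN^n$, and $f(\cb)\le\|\cb\|_1$.
\end{Lemma}

\begin{proof}
Write $\xb=\sum_j\lambda_j\gb_j$ with $\lambda_j\ge0$ and circuits $\gb_j\in\MK$. For each $i$ in turn, decrease the coefficients of circuits whose support contains $i$, until the $i$-th coordinate of the sum is at most $c_i$. The $i$-th coordinate of such a circuit is at least $1$, so this step lowers $\sum_j\lambda_j$ by at most $(x_i-c_i)^+$. It therefore lowers the value of $w$ by at most the same amount, and it increases no coordinate.

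This proves the first statement. The second follows by taking for $\xb$ a maximizer for $\cb$, and the third by taking $\cb'=\ob$.
\end{proof}

\begin{Definition}
A \emph{switch} for a vector $\bb\in\ZZ^d$ is a vector $\yb\in\ZZ^n$ with
\[
S\yb=\ob,\qquad A\yb=\bb,\qquad\|\yb\|_1\le2p .
\]
A family of switches, with repetitions allowed, \emph{fits} in $\cb\in\NN^n$ if the sum of the vectors $|\yb|$ over the family is at most $\cb$.
\end{Definition}

Replacing a summand $\yb^-$ of a vector by $\yb^+$ adds $\bb$ to its image under $A$. Thus a sufficient supply of switches would let us correct an approximate kernel vector to an exact one, contradicting \eqref{primitive}. The following proposition, which is the core of the section, uses this to show that some vector must run out of switches.

\begin{Proposition}\label{step}
Let $\cb\in\NN^n$ satisfy $\cb\le\ub$ and $f(\cb)\ge45p^3$. Then there are $\mb\in\MC(S)$ and $\cb'\in\NN^n$ such that:
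\begin{enumerate}
\item[(a)] $\cb'+|\mb|\le\cb$;
\item[(b)] $f(\cb')\ge f(\cb)-38p^3$;
\item[(c)] no switch for $A\mb$ fits in $\cb'$.
\end{enumerate}
\end{Proposition}

\begin{proof}
\emph{Step 1: small coordinates for the error.} Let $E=\supp(\cb)$. From the support of each row of $S$ that meets $E$, choose one reference index in $E$. Let $E'$ be the set of the remaining indices of $E$.

For $i\in E'$ we define $\mb_i\in\MC(S)$ as follows. If the $i$-th column of $S$ is zero, then $\mb_i=\eb_i$. Otherwise $\mb_i=\eb_i\pm\eb_j$, where $j$ is the reference index of the row containing $i$. In both cases $|\mb_i|\le\cb$. Every $\xb\in\Ker_\RR(S)$ supported on $E$ equals $\sum_{i\in E'}x_i\mb_i$.

Choose a maximal dissociated subsequence $\bb_1,\dots,\bb_q$ of $(A\mb_i)_{i\in E'}$. By tameness, $q\le p$. By maximality, each $A\mb_i$ is a combination of $\bb_1,\dots,\bb_q$ with coefficients $0,\pm1$. Let $\rho(\eb_i)\in\{0,\pm1\}^q$ be such a vector of coefficients for $i\in E'$, put $\rho(\eb_i)=\ob$ for $i\notin E'$, and extend $\rho$ to a linear map $\RR^n\to\RR^q$. Then $\|\rho(\xb)\|_\infty\le\|\xb\|_1$ for all $\xb$, and
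\begin{equation}\label{rho}
A\xb=\sum_{t=1}^q\rho(\xb)_t\,\bb_t\qquad\text{whenever }S\xb=\ob\text{ and }\supp(\xb)\subset E .
\end{equation}

\emph{Step 2: an integer vector that is almost in the kernel.} Let $L$ be the lattice of vectors of $\Ker_\ZZ(A)$ supported on $E$, and let $\Theta=(S,\rho)$. The lattice $\Theta(L)$ has rank at most $p+q\le2p$.

Take $\xb\in\MK$ with $\xb\le\cb$ and $w(\xb)=f(\cb)$. Write $\xb=\sum_j\lambda_j\gb_j$ with $\lambda_j>0$ and circuits $\gb_j\in\MK$; these circuits lie in $L$. Apply Lemma~\ref{pww} to the vectors $\Theta(\gb_j)\in\Theta(L)$ with the weights $\lambda_j/2$, and put $\xb'=2\sum_j\beta_j\gb_j$. Then $\xb'\in\MK$, $\xb'\le\cb$ and $w(\xb')\ge f(\cb)-4p$. Moreover $\Theta(\xb')=2\Theta(\vb)$ for some $\vb\in L$.

Next apply Lemma~\ref{round} to $\xb'$, with $\Phi=(\rho,w)$ and $e=q+1\le2p$. We obtain a real vector $\xb''$ and an integer vector $\zb$, both between $\ob$ and $\cb$, with $\|\zb-\xb''\|_1\le4p$. The difference $\xb''-\xb'$ is supported on $E$ and is annihilated by $S$, $\rho$ and $w$. By \eqref{rho} it is annihilated by $A$, so $\xb''\in\MK$. Using Lemma~\ref{lipschitz} for the last inequality, we get
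\begin{equation}\label{z}
S\zb=2S\vb,\qquad\|\rho(\zb-2\vb)\|_\infty\le4p,\qquad f(\zb)\ge f(\cb)-8p .
\end{equation}

\emph{Step 3: no family consisting of $14p$ switches for each of $\bb_1,\dots,\bb_q$ fits in $\zb$.} Suppose that such a family fits. To each member $\yb$ that is a switch for $\bb_t$, assign the class of $(\rho(\yb),\eb_t)$ in $(\ZZ/2\ZZ)^{2q}$. By linear algebra, the sum of all these classes is also the sum of at most $2q$ of them. Discard the corresponding members, and call the remaining family $\mathcal Y$. The number $n_t$ of switches for $\bb_t$ in $\mathcal Y$ is then even and at least $12p$, and
\[
\sum_{\yb\in\mathcal Y}\rho(\yb)\in2\ZZ^q .
\]

Put $\hb=\sum_{\yb\in\mathcal Y}|\yb|$. Then $\hb\le\zb$ and $\|\hb\|_1\le28p^3$. Since $|\yb|=\yb+2\yb^-$ and $S\yb=\ob$, the vector
\[
S\bigl(\tfrac12(\zb-\hb)\bigr)=S\vb-\sum_{\yb\in\mathcal Y}S\yb^-
\]
is integral. Apply Lemma~\ref{round} to $\frac12(\zb-\hb)$, where $\Phi$ consists of $\rho$ and the coordinate sum. We obtain an integer vector $\rb$ with $\ob\le\rb\le\zb-\hb$ and $S\rb=S\bigl(\frac12(\zb-\hb)\bigr)$, such that
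\begin{equation}\label{r}
\bigl\|\rho\bigl(\rb-\tfrac12(\zb-\hb)\bigr)\bigr\|_\infty\le4p,\qquad\bigl|\,\|\rb\|_1-\tfrac12\|\zb-\hb\|_1\bigr|\le4p .
\end{equation}
By Lemma~\ref{lipschitz} and \eqref{z},
\[
\|\zb-\hb\|_1\ge f(\zb)-28p^3\ge17p^3-8p>8p .
\]
So \eqref{r} shows that $\rb\ne\ob$ and $\rb\ne\zb-\hb$.

Let $\vb_0=\rb+\sum_{\yb\in\mathcal Y}\yb^-$, so that $S\vb_0=S\vb$. Consider the vector
\[
\db=\vb_0-\vb+\tfrac12\sum_{\yb\in\mathcal Y}\yb=\bigl(\rb-\tfrac12(\zb-\hb)\bigr)+\tfrac12(\zb-2\vb),
\]
and put $\eta=\rho(\db)$. The first expression for $\db$ shows that $\eta\in\ZZ^q$. The second, together with \eqref{z} and \eqref{r}, shows that $\|\eta\|_\infty\le6p$. The vector $\db$ is supported on $E$ and $S\db=\ob$, so \eqref{rho} applies to it. As $A\vb=\ob$, this gives
\[
A\vb_0+\sum_{t=1}^q\Bigl(\frac{n_t}2-\eta_t\Bigr)\bb_t=\ob .
\]

Each $n_t/2-\eta_t$ is an integer between $0$ and $n_t$. For each $t$, choose that many of the switches for $\bb_t$ in $\mathcal Y$, and add them to $\vb_0$. The result is a vector $\vb_1\in\Ker_\ZZ(A)$. Adding $\yb$ replaces the summand $\yb^-$ by $\yb^+$, so
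\[
\rb\le\vb_1\le\rb+\hb\le\zb\le\ub .
\]
Since $\rb\ne\ob$ and $\rb+\hb\ne\zb$, the vector $\vb_1$ is neither $\ob$ nor $\ub$. This contradicts \eqref{primitive}. The argument includes the case $q=0$, with the empty family, so in fact $q\ge1$.

\emph{Step 4: conclusion.} Try to build a family as in Step 3 by adding one switch at a time, so that the family always fits in $\zb$. By Step 3 the process gets stuck. Let $\hb'$ be the sum of the vectors $|\yb|$ over the switches chosen up to that point. Then $\hb'\le\zb$ and $\|\hb'\|_1\le28p^3$, and for some $t$ no switch for $\bb_t$ fits in $\zb-\hb'$.

Write $\bb_t=A\mb_i$ with $i\in E'$, and put
\[
\mb=\mb_i,\qquad\cb'=\min\{\zb-\hb',\ \cb-|\mb|\}.
\]
Then $\cb'\in\NN^n$, and (a) and (c) hold. Since $\zb\le\cb$, we have $\|\zb-\cb'\|_1\le28p^3+2$. By Lemma~\ref{lipschitz} and \eqref{z}, we get $f(\cb')\ge f(\cb)-8p-28p^3-2$, which implies (b).
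\end{proof}

\begin{Theorem}\label{tameheight}
If $A$ is $p$-tame, then $\ch(\ub)\le100p^4$ for every $\ub\in\Gr(A)$.
\end{Theorem}

\begin{proof}
We keep the notation above, and assume that $\ch(\ub)>100p^4$. Put $\cb_0=\ub$, so that $f(\cb_0)>100p^4$. Since $100p^4-p\cdot38p^3\ge45p^3$, we can apply Proposition~\ref{step} a total of $p+1$ times in succession. We obtain $\mb_0,\dots,\mb_p\in\MC(S)$ and $\cb_1,\dots,\cb_{p+1}\in\NN^n$ such that, for $0\le j\le p$, we have $\cb_{j+1}+|\mb_j|\le\cb_j$ and no switch for $A\mb_j$ fits in $\cb_{j+1}$.

By tameness, there is a nontrivial relation $\sum_j\varepsilon_jA\mb_j=\ob$ with $\varepsilon_j\in\{0,\pm1\}$. Let $j$ be the least index with $\varepsilon_j\ne0$, and put
\[
\yb=-\varepsilon_j\sum_{k>j}\varepsilon_k\mb_k .
\]
Then $S\yb=\ob$, $A\yb=A\mb_j$ and $\|\yb\|_1\le2p$. Also $|\yb|\le\sum_{k>j}|\mb_k|\le\cb_{j+1}$. Thus $\yb$ is a switch for $A\mb_j$ that fits in $\cb_{j+1}$, a contradiction.
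\end{proof}

\section{A degree bound for the Graver basis}\label{sec:bound}

It remains to observe that the partition found in Section~\ref{sec:structure} makes every matrix tame, with a parameter that is polylogarithmic in the degree.

\begin{Theorem}\label{main}
Let $I_A$ be a toric ideal of degree $V$, and let $\ell=\lceil\log_2(2V)\rceil$. Then $A$ is $p$-tame for $p=\lfloor100\ell^2\log_22\ell\rfloor$. Consequently, $\ch(\ub)\le\kappa(V)$ for every $\ub\in\Gr(A)$.
\end{Theorem}

\begin{proof}
Both statements depend only on the kernel of $A$. We may therefore assume that $\ZZ A=\ZZ^d$, so that $\vol(A)=V$. Choose $Z$ by Theorem~\ref{structure}, and let $S=S_Z$. This is a partition matrix, and by \eqref{onto} we have $\dim S(\Ker_\RR(A))\le36\ell^2\le p$.

For $\mb\in\MC(S)$, the vector $A\mb$ is a difference of two points of $\{\ob,\ab_1,\dots,\ab_n\}$, and it lies in the span of $A|Z$. Hence these vectors span a space $H$ of dimension $r\le8\ell^2$. Among them choose a basis $\db_1,\dots,\db_r$ of $H$ whose determinant has the largest absolute value. By Cramer's rule, the coordinates of each $A\mb$ in this basis lie in $[-1,1]$. By Lemma~\ref{volume}(d), the lattice $\Gamma=\ZZ\db_1+\dots+\ZZ\db_r$ has index at most $V$ in $\ZZ^d\cap H$.

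Let $\mb_0,\dots,\mb_p\in\MC(S)$. In the chosen coordinates, the subsums of $A\mb_0,\dots,A\mb_p$ lie in a box whose sides have length at most $p+1$. This box contains at most $(p+2)^r$ points of each coset of $\Gamma$. If the sequence were dissociated, we would therefore have
\[
2^{p+1}\le V(p+2)^{8\ell^2}.
\]
Since $p+2\le102\ell^3\le(2\ell)^7$, this would give $p+1\le\ell+56\ell^2\log_22\ell$, which is false. So $A$ is $p$-tame, and Theorem~\ref{tameheight} gives $\ch(\ub)\le100p^4\le\kappa(V)$.
\end{proof}

\begin{Corollary}\label{degree}
Let $I_A$ have degree $V$, and let $\ub\in\Gr(A)$. For every norm on $\RR^n$ there is a circuit $\gb$ conformal to $\ub$ with $\|\ub\|\le\kappa(V)\|\gb\|$. In particular,
\[
\deg\Gr(A)\le\kappa(V)\cdot\deg\MC(A)\le\kappa(V)\cdot V .
\]
The same bounds hold for every reduced Gr\"obner basis of $I_A$ and, if $I_A$ is positively graded, for every minimal Markov basis.
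\end{Corollary}

\begin{proof}
The first statement follows from Theorem~\ref{main} and the triangle inequality. It applies to the function $\deg$, which is a norm.

The inequality $\deg\MC(A)\le V$ is \cite[(4.4)]{St2} when $I_A$ is homogeneous. In general, consider the matrix with columns $(1,\ob),(1,\ab_1),\dots,(1,\ab_n)$. Its toric ideal is homogeneous of degree $V$, and each circuit $\gb$ of $A$ gives its circuit $(-\sum_ig_i,\gb)$, of the same degree as $\gb$. Finally, the bases in the last statement are subsets of $\Gr(A)$.
\end{proof}

Enlarging the bouquets of a matrix, as in the generalized Lawrence matrices of \cite{PTV}, can make its degree arbitrarily large. It has no effect on circuit heights.

\begin{Corollary}\label{bouquet}
Let $V_B$ be the degree of the bouquet ideal $I_{A_B}$ of $A$. Then every element of $\Gr(A)$ has circuit height at most $\kappa(V_B)$, and
\[
\deg\Gr(A)\le\kappa(V_B)\cdot\deg\MC(A).
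\]
\end{Corollary}

\begin{proof}
By \cite[Theorem A]{PTV}, the linear map $\ub\mapsto B(\ub)=\sum_iu_i\cb_{B_i}$ takes $\Gr(A_B)$ onto $\Gr(A)$ and $\MC(A_B)$ onto $\MC(A)$. The bouquet-index-encoding vectors $\cb_{B_i}$ have disjoint supports, so $B(\gb)$ is conformal to $B(\ub)$ if and only if $\gb$ is conformal to $\ub$. Hence $\ch(B(\ub))=\ch(\ub)$. Now apply Theorem~\ref{main} to $A_B$, and use the triangle inequality as before.
\end{proof}

The next example shows that the circuit height does grow with the degree.

\begin{Example}\label{lower}
Let $k\ge3$, and let $A$ have the $2k$ columns $2\eb_i$ and $\eb_i+\eb_{i+1}$ in $\ZZ^k$, with indices taken modulo $k$. The ideal $I_A$ is homogeneous. The lattice $\ZZ A$ has index $2$ in $\ZZ^k$, and $P_A$ is twice the standard simplex, so $V=2^{k-1}$.

A vector of $\Ker_\RR(A)$ is determined by its coordinates $y_i$ at the columns $\eb_i+\eb_{i+1}$, which are arbitrary. Its coordinate at $2\eb_i$ is $-(y_{i-1}+y_i)/2$. It is integral exactly when the $y_i$ are integers of the same parity. Hence the vector $\ub$ given by $\yb=(1,\dots,1)$ lies in $\Gr(A)$.

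The kernel vectors conformal to $\ub$ are those with $\yb\ge\ob$. The circuits among them are the quadrics $\gb_i$ given by $\yb=2\eb_i$. These are linearly independent, and $\ub=\frac12(\gb_1+\dots+\gb_k)$. Therefore
\[
\ch(\ub)=\frac k2=\frac12\log_2(2V).
\]
\end{Example}

The largest circuit height of a Graver basis element, over all toric ideals of degree at most $V$, thus lies between constant multiples of $\log V$ and $\log^9V$. This leaves two natural problems.

\begin{Question}
Is $\ch(\ub)=O(\log V)$ for all $\ub\in\Gr(A)$? Is $\deg\Gr(A)\le V$ for every toric ideal of degree $V$?
\end{Question}

By Corollary~\ref{degree}, a counterexample to the second statement, or to \cite[Conjecture 4.1]{St2} for toric varieties, must contain a circuit of degree greater than $V/\kappa(V)$. In other words, a single hypersurface among its coordinate projections must account for its whole degree, up to a power of the logarithm.

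\end{document}
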